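\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.2cm]{geometry}
\setlist[enumerate,1]{label=\normalfont(\alph*),leftmargin=*}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\etop}{e_{\mathrm{top}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bk}{Bk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Exc}{Exc}
\newtheorem{tw}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{dfn}[tw]{Definition}
\newtheorem{lem}[tw]{Lemma}
\newtheorem{prop}[tw]{Proposition}
\newtheorem{problem}[tw]{Problem}
\newtheorem{rem}[tw]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness for planar curves and affine surfaces]{Finiteness for planar curves and affine surfaces\\ of log general type}
\author{Claude}
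\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth complex affine surface of log general type, for instance the complement of a planar curve. We prove that, after removing some affine lines, $S$ is a toroidal filling of a pair whose complexity is bounded linearly by the log canonical volume of $S$. Hence for every value of the Euler characteristic such surfaces fall, up to affine lines, into finitely many series. We deduce a logarithmic Noether inequality for the Euler characteristic, and we show that the volumes form a closed set of order type $\omega^\omega$. For planar curves with any singularities, genera and number of components, and with complement of log general type, we bound the Cremona degree and the rank of the fundamental group of the complement in terms of the Euler characteristic. The proofs use the almost minimal model program with coefficient $\frac{25}{26}$.
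\end{abstract}

\maketitle

\section{Main result}

\subsection{Main results and corollaries}
All varieties are complex. Let $S$ be a smooth affine surface. Write $S=X\setminus D$, where $(X,D)$ is an \emph{nc pair}: $X$ is a smooth projective surface and $D$ is a reduced divisor whose only singularities are nodes. The number
\[
\vol(S)=\lim_{m\to\infty}\tfrac{2}{m^2}\,h^0(m(K_X+D))
\]
depends only on $S$, and $S$ is of \emph{log general type} if it is positive. Closed curves in $S$ isomorphic to $\C^1$ and $\C^*$ are called \emph{affine lines} and \emph{annuli}.

Assuming the Negativity Conjecture, which says that $\kappa(K_X+\frac12D)=-\infty$ when $S$ is $\Q$-acyclic, Palka and Pe\l ka \cite{PP17,PP20} classified planar rational cuspidal curves with complements of log general type. They found that all these complements arise from a few configurations by blowing up nodes. Pe\l ka \cite{Pe21} extended this, under the same assumption, to all $\Q$-acyclic surfaces of log general type. Such surfaces have $\etop(S)=1$, which is the smallest possible value. This suggests the following question.

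\begin{problem}
Do smooth affine surfaces of log general type with a given Euler characteristic form finitely many series?
\end{problem}

We answer it for every Euler characteristic, with no further hypothesis.

\begin{tw}\label{thm:main}
For every integer $e$ there are finitely many families of nc pairs with the following property. Every smooth affine surface $S$ of log general type with $\etop(S)\leq e$ becomes, after removing at most $e-1$ disjoint affine lines, a filling of a member of one of these families.
\end{tw}

A \emph{family of nc pairs} is a smooth projective morphism onto a smooth connected variety, together with a relative normal crossing divisor.

\begin{dfn}[Fillings]\label{def:filling}
Let $(X',D')$ be an nc pair and let $D'=\{xy=0\}$ near a node $p$. A primitive vector $a=(u,w)\in\Z_{>0}^2$ defines a monomial valuation $\nu_a$ with $\nu_a(x)=u$ and $\nu_a(y)=w$. We denote by $A_a$ the corresponding curve over $p$.

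At each node choose no vector, one primitive vector, or two vectors forming a basis of $\Z^2$. Let $X''\to X'$ be the shortest sequence of blowups extracting all the chosen curves $A_a$. Let $D''$ be the reduced total transform of $D'$ minus $\sum A_a$. We call $X''\setminus D''$ a \emph{filling} of $(X',D')$.
\end{dfn}

Thus a filling adds to $X'\setminus D'$ an annulus for each single vector, and two intersecting affine lines for each pair of vectors.

Theorem \ref{thm:main} follows from a linear estimate in terms of the volume. For an nc pair with components $D_i$ we define the \emph{complexity}
\[
c(X,D)=b_2(X)+\#D+p_a(D)+\sum_i|K_X\cdot D_i|.
\]

\begin{tw}[Linear bounds]\label{thm:linear}
Let $S$ be a smooth affine surface of log general type.
\begin{enumerate}
\item\label{it:structure} \emph{(Structure)} There is an nc pair $(X',D')$ with affine $X'\setminus D'$ and
\[
c(X',D')\leq 10^5\vol(S)+3000,
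\]
which has a filling isomorphic to an affine open subset $S^\circ\subseteq S$. Moreover, $\vol(S^\circ)=\vol(S)$ and $S\setminus S^\circ$ consists of at most $\etop(S)-1$ disjoint affine lines.
\item\label{it:Noether} \emph{(A Noether inequality)} If $S$ contains no affine line then
\[
\etop(S)\leq 45000\vol(S)+1400.
\]
\item\label{it:pi1} \emph{(Topology)} There is an absolute constant $C$ such that $\pi_1(S)$ is generated by at most $C(\vol(S)+1)$ elements, and the sum of the Betti numbers of $S$ over any field is at most $C\etop(S)$.
\end{enumerate}
\end{tw}

Part \ref{it:Noether} is a converse to the logarithmic Bogomolov--Miyaoka--Yau inequality $\vol(S)\leq3\etop(S)$. The next result parallels the J\o rgensen--Thurston theorem on hyperbolic $3$-manifolds \cite[Chapters 5, 6]{Th}, with annuli in the role of short geodesics.

\begin{tw}[The set of volumes]\label{thm:volumes}
The set $\V\subseteq\R$ of volumes of smooth affine surfaces of log general type is closed and well ordered, of order type $\omega^\omega$. Surfaces of a given volume which contain no affine line lie in finitely many families. In particular, they have finitely many diffeomorphism types.
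\end{tw}

By the \emph{combinatorial type} of a planar curve we mean the dual graph of its total transform on the minimal log resolution, weighted by genera and self-intersection numbers.

\begin{tw}[Geometric properties of planar curves]\label{thm:curves}
There are an absolute constant $C$ and functions $d(e)$, $n(e)$ such that the following hold for every reduced curve $\bar E\subseteq\P^2$ whose complement is of log general type and has Euler characteristic $e$.
\begin{enumerate}
\item\label{it:Cremona} \emph{(Cremona degree)} The surface $\P^2\setminus\bar E$ has an open subset isomorphic to the complement of a planar curve of degree at most $d(e)$. Hence some Cremona transformation maps $\bar E$ into a curve of degree at most $d(e)$.
\item\label{it:special} \emph{(A special rational curve)} If $\bar E$ is irreducible and $\deg\bar E>\exp(Ce)$ then $\P^2\setminus\bar E$ contains an affine line or an annulus. In particular, some rational curve meets $\bar E$ in at most two points.
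\item\label{it:group} \emph{(The fundamental group)} The group $\pi_1(\P^2\setminus\bar E)$ is generated by at most $Ce$ elements.
\item\label{it:Zariski} \emph{(Zariski tuples)} Consider curves of the same combinatorial type as $\bar E$ whose complements are of log general type and contain no affine line. These complements have at most $n(e)$ diffeomorphism types.
\end{enumerate}
\end{tw}

Here $e=3-\etop(\bar E)$, which equals $1+b_1(\bar E)$ if $\bar E$ is irreducible. So the bounds depend only on the homeomorphism type of $\bar E$, and not on its degree.

\begin{rem}
Log general type is needed: the surfaces $\C^*\times(\C^1\setminus\{1,\dots,k\})$ have $\etop=0$ and unbounded first Betti numbers. A surface with no affine lines and no annuli, for example a Brody hyperbolic one, is itself a member of one of the families in Theorem \ref{thm:main}.
\end{rem}

\subsection{Discussion of some results in the literature}
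Fillings by annuli are the \emph{expansions} used by tom Dieck and Petrie \cite{tDP93} to construct homology planes; see also \cite[Definition 1.4]{Pe21}. Zaidenberg \cite[1.6]{Za95} asked whether boundaries of $\Q$-acyclic surfaces of log general type have finitely many Eisenbud--Neumann diagrams. This follows from the work of Tono \cite{To05}. The stronger Finiteness Conjecture \cite[Conjecture 1.1(c)]{Pe21} asks to bound the part of the boundary outside the twigs. Palka \cite{Pa19} proved it for complements of rational cuspidal curves. Proposition \ref{prop:boundary} gives it for every Euler characteristic.

For rational cuspidal curves, the Coolidge--Nagata conjecture proved in \cite{KP17} gives Cremona degree one. The model for Theorem \ref{thm:curves}\ref{it:special} is the conditional existence of special lines and annuli in \cite{PP20}.

The closest general result is due to Alexeev \cite{Al94}; see also \cite{AM04}. He showed that log surfaces of bounded volume map birationally to a bounded class, reduced to blowups of nodes, and deduced that volumes are well ordered. The idea of lowering the boundary coefficients by a fixed amount comes from there. Alexeev and Liu \cite{AL19} described accumulation points of volumes of log canonical surfaces and constructed iterated ones. Their construction is compared with Dehn filling in \cite{Fil}. What we add is the linear bound and the exact description of affine surfaces over the bounded models. The logarithmic Noether inequality of Tsunoda and Zhang \cite{TZ92} bounds $h^0(K_X+D)$ rather than $\etop(S)$.

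We do not prove the Negativity Conjecture, and we do not list the families in Theorem \ref{thm:main}. We have not tried to optimize the constants.

\subsection{Scheme of the proof}
We apply Palka's almost minimal model program \cite{Pa19,Pa24} to $(X,rD)$ with $r=\frac{25}{26}$ instead of $r=\frac12$. In Section \ref{sec:prelim} we show that for this $r$ the program never ends with a Mori fiber space, and that it only undoes a filling and removes affine lines. In Section \ref{sec:bounds} we use that $r<1$, so that the resulting nef divisor detects self-intersection numbers of boundary components. This bounds them, and Noether's formula then bounds the number of components. Theorems \ref{thm:main} and \ref{thm:volumes} are proved in Section \ref{sec:finiteness}. The remaining consequences are derived in Section \ref{sec:consequences}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Log surfaces}
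For the minimal model program (MMP) we refer to \cite{KM98}. Let $(X,D)$ be an nc pair with affine $X\setminus D$. Then $D$ is connected and is the support of an ample divisor \cite{Go69}. We write $\#D$ for the number of its components and $\beta(L)=L\cdot(D-L)$ for a component $L$. The pair is \emph{minimal} if $D$ contains no $(-1)$-curve with $\beta\leq2$.

A \emph{tip} is a smooth rational component with $\beta=1$. A \emph{twig} is a chain $T=T_1+\dots+T_k$ of smooth rational components with $\beta\leq2$, such that $T_1$ is a tip. Put $d(T)=\det[-T_i\cdot T_j]$, with $d(0)=1$. If all $T_i^2\leq-2$ then $T$ is negative definite and $d(T)\geq2$. If moreover $T\neq D$, the \emph{bark} $\Bk T$ is the $\Q$-divisor supported on $T$ such that $T_i\cdot\Bk T=T_i\cdot(K_X+D)$ for all $i$. It is effective, and its coefficient at $T_k$ is $1/d(T)$; see \cite[\S6]{Fu82}.

We use the logarithmic Bogomolov--Miyaoka--Yau inequality in the following form, see \cite{La03} and \cite[Corollary 2.5]{Pa11}. For a smooth affine surface of log general type,
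\begin{equation}\label{eq:BMY}
\vol(S)\leq3\etop(S),\qquad\text{in particular }\etop(S)\geq1.
\end{equation}

A projective pair $(Y,\Gamma)$ is \emph{$\R$-complementary} if there is $\Gamma^+\geq\Gamma$ such that $(Y,\Gamma^+)$ is log canonical and $K_Y+\Gamma^+\sim_\R0$.

\begin{lem}[{\cite[Theorem 1.3]{LS23}}]\label{lem:LS}
Let $Y$ be an $\R$-complementary projective surface and let $B\neq0$ be an effective Weil divisor. The supremum of those $s\geq0$ for which $(Y,sB)$ is $\R$-complementary either equals $1$ or is at most $\frac{12}{13}$.
\end{lem}

\begin{lem}[A uniform threshold]\label{lem:psef}
If $(X,D)$ is an nc pair and $K_X+D$ is big then $K_X+\frac{12}{13}D$ is pseudoeffective.
\end{lem}

\begin{proof}
Suppose not. Then $K_X+sD$ is not pseudoeffective for some rational $s\in(\frac{12}{13},1)$. The MMP for $(X,sD)$ ends with a klt Mori fiber space $(Y,sB)$, where $B$ is the direct image of $D$. The divisor $K_Y+B$ is big.

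If the base is a curve then a general fiber $F$ satisfies $B\cdot F\geq3$ and $sB\cdot F<2$, which is impossible. Hence $-(K_Y+sB)$ is ample and $B\neq0$. Adding a general ample $\Q$-divisor we see that $(Y,sB)$ is $\R$-complementary. By Lemma \ref{lem:LS}, so is $(Y,s'B)$ for every $s'\in(s,1)$. Thus $-(K_Y+B)$ is pseudoeffective; a contradiction.
\end{proof}

\subsection{Morphisms of nc pairs}

\begin{lem}[Recognizing fillings]\label{lem:filling}
Let $\psi\colon X\to X'$ be a birational morphism such that $(X,D)$ and $(X',D')$ are nc pairs, $D'=\psi_*D$, and $S=X\setminus D$ is affine. Put $S'=X'\setminus D'$.
\begin{enumerate}
\item\label{it:open} $S'\cong S\setminus\Exc\psi$. In particular, $S'$ is affine.
\item\label{it:fill} There is a union $\Lambda\subseteq S$ of $\ell\geq0$ disjoint affine lines such that $S^\circ=S\setminus\Lambda$ is a filling of $(X',D')$. We have $\etop(S)\geq\etop(S')+\ell$.
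\item\label{it:nolines} If $S$ contains no affine line then $\etop(S)=\etop(S')$. If in addition $(X,D)$ is minimal then it is the pair $(X'',D'')$ from Definition \ref{def:filling}.
\item\label{it:forms} For both $S$ and $S^\circ$ the space of logarithmic $m$-canonical forms is
\begin{equation}\label{eq:forms}
\{\eta\in H^0(m(K_{X'}+D')):\ \nu_a(\eta)\geq m\text{ for every vector }a\text{ of the filling}\}.
\end{equation}
Here $\nu_a(\eta)=\nu_a(f)$ if $\eta=f\cdot(\frac{dx\wedge dy}{xy})^m$ near the node. In particular, $\vol(S^\circ)=\vol(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{it:open} The divisor $D$ is connected and not negative definite, so $\psi(D)=D'$. Since $S$ contains no complete curve, all base points of $\psi^{-1}$ lie on $D'$. The complement of a divisor in a smooth affine surface is affine.

\ref{it:fill} Let $p\in D'$ be a base point of $\psi^{-1}$. The dual graph of the total transform of the germ $(D',p)$ is a tree. Its vertices are the exceptional curves and the one or two branches of $D'$. If $p$ is a node, let $\Pi$ be the path joining the two branches. Otherwise put $\Pi=\emptyset$.

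By induction on the number of blowups, the exceptional curves in $\Pi$ are of the form $A_a$, and adjacent ones correspond to bases of $\Z^2$. They have log discrepancy $0$ with respect to $(X',D')$. All other exceptional curves have log discrepancy at least $1$.

Call a vertex \emph{interior} if it is not contained in $D$, and let $G$ be the subgraph formed by the remaining vertices. Since $D$ is connected, each connected component of $G$ contains a branch of $D'$. Since $S$ is affine, each interior vertex is adjacent to $G$. The graph is a tree, so we obtain two consequences.
\begin{itemize}[leftmargin=*]
\item The path $\Pi$ has at most two interior vertices. If it has two then they are adjacent.
\item An interior vertex off $\Pi$ is joined to $G$ by exactly one edge and is adjacent to no other interior vertex. Otherwise it would lie on a loop or on a path between the two branches.
\end{itemize}
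Let $\Lambda$ be the union, over all $p$, of the parts in $S$ of the interior curves off $\Pi$. These are disjoint affine lines.

The interior vertices of the paths define a filling $X''\setminus D''$. The morphism $\psi$ factors through $X''$, and the direct image of $D$ there is $D''$. Part \ref{it:open} applied to $X\to X''$ gives $X''\setminus D''=S\setminus\Lambda$. An annulus contributes $0$ to $\etop(S)-\etop(S')$, while a single line or a pair of intersecting lines contributes $1$.

\ref{it:nolines} Now $S\setminus S'$ consists of disjoint annuli, and all curves contracted by $X\to X''$ lie in $D$. If there were any, the last exceptional curve would be a $(-1)$-curve with $\beta\leq2$.

\ref{it:forms} A section of $m(K_{X'}+D')$ has at most logarithmic poles along every exceptional curve. It has no pole along curves of log discrepancy at least $1$, and its order along $A_a$ is $\nu_a(\eta)-m$.
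\end{proof}

\subsection{Almost minimal models}
From now on we put
\[
r=\tfrac{25}{26}=\tfrac12\left(1+\tfrac{12}{13}\right).
\]
Let $(X,D)$ be an nc pair such that $S=X\setminus D$ is affine and of log general type. By Lemma \ref{lem:psef}, $K_X+rD$ is big. So the MMP for $(X,rD)$ ends with a pair $(Y,rB)$ for which $K_Y+rB$ is nef. The morphism $X\to Y$ factors through the minimal resolution of $Y$:
\[
X\overset{\psi}{\longrightarrow}X'\overset{\alpha}{\longrightarrow}Y.
\]
Put $D'=\psi_*D$. The pair $(X',rD')$ is called an \emph{almost minimal model} of $(X,rD)$.

We use the following theorem of Palka \cite[Theorem 1.1(2)]{Pa24}: \emph{if $X$ is smooth, $D$ is reduced and $(X,rD)$ is $(1-r)$-dlt, then every almost minimal model of $(X,rD)$ is $(1-r)$-dlt.} The condition means that on some log resolution every exceptional curve has coefficient smaller than $r$ in the log pullback of the boundary.

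\begin{prop}[Properties of the almost minimal model]\label{prop:amm}
Put $N=\alpha^*(K_Y+rB)=K_{X'}+\Delta$.
\begin{enumerate}
\item\label{it:nc} $(X',D')$ is an nc pair, and $X'\setminus D'$ is affine and of log general type.
\item\label{it:Delta} $0\leq\Delta\leq rD'$.
\item\label{it:neg} If a component $L$ of $D'$ satisfies $K_{X'}\cdot L<0$ then its coefficient in $\Delta$ is $r$, and $(K_{X'}+rD')\cdot L\geq0$.
\item\label{it:ND} $N$ is nef, $N\cdot D'\leq26\vol(S)$ and $\vol(K_{X'}+D')\leq4\vol(S)$.
\end{enumerate}
\end{prop}

\begin{proof}
\ref{it:nc} The blowup of a node of $D$ has coefficient $2r-1<r$, so Palka's theorem applies. In particular, $(X',rD')$ is log canonical. A singularity of a reduced curve on a smooth surface, other than a node, has log canonical threshold at most $\frac56<r$. So $D'$ is nodal. By Lemma \ref{lem:filling}\ref{it:open}, $X'\setminus D'$ is an affine open subset of $S$, hence is of log general type.

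\ref{it:Delta} The divisor $K_X+rD-\psi^*N$ is effective and exceptional over $Y$. Therefore $rD'-\Delta$ is effective and $\alpha$-exceptional. Since $K_{X'}$ is $\alpha$-nef, the negativity lemma gives $\Delta\geq0$.

\ref{it:neg} Such an $L$ is not contracted by $\alpha$, so it is not a component of $rD'-\Delta$. Hence $(K_{X'}+rD')\cdot L\geq N\cdot L\geq0$.

\ref{it:ND} By the proof of \ref{it:Delta},
\[
N\cdot(K_{X'}+rD')=N^2=\vol(K_{X'}+rD')=\vol(K_X+rD)\leq\vol(S).
\]
The divisor $M=K_{X'}+\frac{12}{13}D'$ is pseudoeffective by Lemma \ref{lem:psef}. Thus $0\leq N\cdot M=N^2-\frac1{26}N\cdot D'$. Finally, $K_{X'}+D'+M=2(K_{X'}+rD')$, so $\vol(K_{X'}+D')\leq4N^2$.
\end{proof}

\section{Restrictions on the geometry of almost minimal models}\label{sec:bounds}

In this section we prove Theorem \ref{thm:linear}\ref{it:structure},\ref{it:Noether}. We keep the notation of Proposition \ref{prop:amm}. Write $D'=\sum D_i$ and put
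\[
K=K_{X'},\qquad v=\vol(S),\qquad g=p_a(D'),\qquad k_i=K\cdot D_i,\qquad \lambda_i=(K+D')\cdot D_i.
\]
By adjunction, $\lambda_i=2p_a(D_i)-2+\beta(D_i)$ and $\sum\lambda_i=2g-2$. Proposition \ref{prop:amm}\ref{it:neg} gives
\begin{equation}\label{eq:negative}
k_i<0\quad\Longrightarrow\quad k_i+25\lambda_i\geq0.
\end{equation}
Hence a smooth rational component with $\beta\leq2$ has $k_i\geq0$, that is, $D_i^2\leq-2$. Since $D'$ supports an ample divisor, it is not a rational chain. Its maximal twigs are therefore disjoint and negative definite. Let $t$ be their number. We have $\lambda_i=-1$ for the $t$ tips and $\lambda_i\geq0$ for all other components.

\subsection{The genus and the number of twigs}

\begin{lem}\label{lem:twigs}
We have $4g+t\leq104v+4$.
\end{lem}

\begin{proof}
Let $\Bk D'$ be the sum of the barks of the maximal twigs, and put $P=K+D'-\Bk D'$. We first show that $P$ is nef.

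The divisor $P$ is orthogonal to the twigs. Let $D_i$ be any other component. Let $n_i$ be the number of points in which it meets the remaining components not contained in twigs. Then
\begin{equation}\label{eq:PDi}
P\cdot D_i=\lambda_i-\sum_T\frac1{d(T)}=2p_a(D_i)-2+n_i+\sum_T\Big(1-\frac1{d(T)}\Big),
\end{equation}
where $T$ runs over the maximal twigs meeting $D_i$. This is non-negative if $p_a(D_i)\geq1$ or $n_i\geq2$. If $p_a(D_i)=0$ and $n_i=1$ then at least two twigs meet $D_i$, so it is non-negative again.

Assume that $n_i=0$, so $D'$ consists of $D_i$ and twigs. Let $H$ be the projection of $D_i$ onto the orthogonal complement of the twigs. It is effective, and $H^2>0$ because $D'$ supports an ample divisor. So $H$ is nef, and $P\cdot D_i=P\cdot H=(K+D')\cdot H\geq0$.

The divisor $P-N=D'-\Delta-\Bk D'$ has non-negative coefficients off the twigs. It meets every component of a twig non-positively, because $N$ is nef. Since the twigs are negative definite, $P-N$ is effective. Hence $P\cdot L\geq N\cdot L\geq0$ for every curve $L\not\subseteq D'$. Thus $P$ is nef.

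It follows that $P$ is the positive part of $K+D'$, so $P^2\leq4v$ by Proposition \ref{prop:amm}\ref{it:ND}. Lemma \ref{lem:psef} gives
\[
0\leq P\cdot(K+\tfrac{12}{13}D')=P^2-\tfrac1{13}P\cdot D'.
\]
Summing \eqref{eq:PDi} we obtain $2g-2+\frac t2\leq P\cdot D'\leq52v$.
\end{proof}

\subsection{The canonical degrees of the components}
Put $k^+=\sum_{k_i>0}k_i$ and $k^-=\sum_{k_i<0}|k_i|$.

\begin{lem}[The basic inequality]\label{lem:basic}
We have $k^+\leq3380v+104$ and $k^-\leq2600v+50$.
\end{lem}

\begin{proof}
Write $\Delta=\sum\delta_iD_i$, so $0\leq\delta_i\leq r$. We have
\[
N\cdot D'=K\cdot(D'-\Delta)+\Delta\cdot(K+D')=\sum_i\big((1-\delta_i)k_i+\delta_i\lambda_i\big).
\]
If $k_i<0$ then $\delta_i=r$, and the $i$-th summand is non-negative by \eqref{eq:negative}. If $k_i\geq0$ then the summand is at least $\frac1{26}k_i-1$ for a tip and at least $\frac1{26}k_i$ otherwise. By Proposition \ref{prop:amm}\ref{it:ND} and Lemma \ref{lem:twigs},
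\[
k^+\leq26(N\cdot D'+t)\leq26(130v+4).
\]
The sum of the positive $\lambda_i$ equals $2g-2+t\leq104v+2$, so the bound on $k^-$ follows from \eqref{eq:negative}.
\end{proof}

\subsection{The number of components}

\begin{lem}\label{lem:euler}
We have $\etop(X')\leq44000v+1380$.
\end{lem}

\begin{proof}
Since $0\leq\Delta\leq D'$ and $N$ is nef,
\[
-K^2=-N^2+N\cdot\Delta+K\cdot\Delta\leq N\cdot D'+k^+\leq3406v+104.
\]
We claim that $\chi:=\chi(\mathcal O_{X'})\leq3380v+106$. If $\kappa(X')\leq0$ then $\chi\leq2$. If $\kappa(X')=2$ then the classical Noether inequality gives $\chi\leq\frac12\vol(K_X)+3\leq\frac12v+3$.

If $\kappa(X')=1$ then the canonical bundle formula gives $K\equiv(\chi-2)F+E$, where $F$ is a fiber of the elliptic fibration and $E$ is effective and vertical. Some $D_i$ is horizontal, because $D'$ supports an ample divisor. So either $\chi\leq2$ or $\chi-2\leq k_i\leq k^+$. This proves the claim.

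The lemma now follows from Noether's formula $\etop(X')=12\chi-K^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}\ref{it:structure},\ref{it:Noether}]
Put $S'=X'\setminus D'$. Since $S'$ is affine, $H^1(X',D';\Q)\cong H_3(S';\Q)=0$. So $b_1(X')\leq b_1(D')\leq2g$. We also have $\etop(D')=1-b_1(D')+\#D'$. Therefore,
\begin{equation}\label{eq:betti}
b_2(X')\leq\etop(X')+4g,\qquad \etop(S')+\#D'\leq\etop(X')+2g.
\end{equation}
Here $\etop(S')\geq1$ by \eqref{eq:BMY}, and $g\leq26v+1$ by Lemma \ref{lem:twigs}. Lemmas \ref{lem:basic} and \ref{lem:euler} give
\[
c(X',D')\leq2\etop(X')+7g+k^++k^-\leq10^5v+3000.
\]
The remaining assertions of \ref{it:structure} follow from Lemma \ref{lem:filling}\ref{it:fill},\ref{it:forms}. If $S$ contains no affine line then $\etop(S)=\etop(S')$ by Lemma \ref{lem:filling}\ref{it:nolines}, so \eqref{eq:betti} gives \ref{it:Noether}.
\end{proof}

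\section{Finiteness and the set of volumes}\label{sec:finiteness}

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{eq:BMY} and Theorem \ref{thm:linear}\ref{it:structure}, it suffices to prove the following.

\begin{lem}\label{lem:bounded}
The nc pairs $(X',D')$ with affine $X'\setminus D'$ and with bounded complexity are members of finitely many families.
\end{lem}

\begin{proof}
We have $|D_i^2|\leq|K_{X'}\cdot D_i|+2p_a(D_i)+2$ and
\[
\sum_ip_a(D_i)+\sum_{i<j}D_i\cdot D_j=p_a(D')+\#D'-1.
\]
Hence
\begin{equation}\label{eq:matrix}
\sum_{i,j}|D_i\cdot D_j|\leq4c(X',D'),
\end{equation}
so only finitely many intersection matrices occur.

For each of them fix positive integers $h_i$ such that $H=\sum h_iD_i$ meets every $D_i$ positively. They exist because $D'$ is the support of an ample divisor. Every other curve meets $D'$, so $H$ is ample by the Nakai criterion.

The numbers $H^2$, $H\cdot K_{X'}$, $H\cdot D'$ and $K_{X'}\cdot D'$ are bounded. By the Hodge index theorem, $K_{X'}^2$ is bounded from above. The divisor $K_{X'}+4H$ is very ample by Reider's theorem \cite{Re88}. So $X'$ and $D'$ embed in $\P^5$ with bounded degrees, and are parameterized by a scheme of finite type. Stratifying it we obtain the required families.
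\end{proof}

\subsection{Volumes of fillings}
After a finite \'etale base change we may assume that the nodes in each family, and the branches at them, are labelled. A choice of vectors $a_1,\dots,a_n$ as in Definition \ref{def:filling} then gives a filling of every member. These fillings form a family, which has simple normal crossings after blowing up the remaining nodes.

The volume of the log canonical divisor is constant in a smooth projective family with a reduced relative snc boundary \cite[Theorem 1.8]{HMX13}. So the volume of the filling does not depend on the member. We denote it by $V(a_1,\dots,a_n)$.

\begin{lem}[Monotonicity]\label{lem:monotone}
Write $a_j=(u_j,w_j)$. The function $V$ is non-decreasing with respect to the coordinatewise order, and for $k\leq n$
\[
0\leq V(a_1,\dots,a_k)-V(a_1,\dots,a_n)\leq\sum_{j>k}\frac1{u_jw_j}.
\]
\end{lem}

\begin{proof}
Use \eqref{eq:forms}. The valuation $\nu_{(u,w)}$ is non-decreasing in $u$ and $w$. The inequality $\nu_{(u,w)}\geq m$ imposes at most $\frac{m^2}{2uw}+O(m)$ linear conditions.
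\end{proof}

\begin{lem}[Removing an annulus]\label{lem:strict}
Let $S=X''\setminus D''$ be an affine filling of log general type. Let $A=A_a$, where $a$ is the only vector chosen at its node. Then $\vol(S\setminus A)>\vol(S)$.
\end{lem}

\begin{proof}
The divisor $D''$ is connected and meets $A$ in two points, so $A$ lies on a cycle $Z\leq D''+A$. We claim that the MMP for $(X'',D''+A)$ contracts no component of $Z$.

Let $(Y,B)$ be an intermediate model on which none has been contracted, and let $L\subseteq Y$ be the image of one of them. At least two points of the normalization $\tilde L$ lie over singular points of $B$. The different on $\tilde L$ is effective and has coefficient at least $1$ at such points \cite[\S4.1]{Ko13}. By adjunction $(K_Y+B)\cdot L\geq0$, so $L$ is not contracted at the next step. This proves the claim.

Let $K_{X''}+D''+A=P+R$ and $K_{X''}+D''=P_1+R_1$ be the Zariski decompositions. By the claim, $A$ is not a component of $R$. By the minimality of the negative part, $R\leq R_1+A$. So $E=P-P_1=R_1+A-R$ is effective and nonzero.

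We have $P^2-P_1^2=P\cdot E+P_1\cdot E\geq0$. If equality held, we would get $P\cdot E=E^2=0$, contrary to the Hodge index theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:volumes}}
Fix $v>0$. Theorem \ref{thm:linear}\ref{it:structure} and Lemma \ref{lem:bounded} give finitely many families whose affine fillings realize all of $\V\cap(0,v]$. Let $\V_n\subseteq\V\cap(0,v]$ consist of the volumes of those affine fillings which use at most $n$ vectors. The set $\V_0$ is finite. The number of nodes is bounded, so $\V\cap(0,v]=\V_{n_0}$ for some $n_0$.

Consider a sequence $S_i$ of such fillings. Passing to a subsequence, we may assume that they come from one family and use vectors $a_1^{(i)},\dots,a_n^{(i)}$ at the same nodes. We may also assume that each coordinate is non-decreasing in $i$, that the first $k$ vectors are constant, and that the others are unbounded. By Lemma \ref{lem:monotone}, the sequence $\vol(S_i)$ is non-decreasing and
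\begin{equation}\label{eq:limit}
\lim_{i\to\infty}\vol(S_i)=V(a_1,\dots,a_k).
\end{equation}
The right-hand side is the volume of the affine surface obtained from any $S_i$ by removing the curves given by the last $n-k$ vectors.

Hence $\V$ is closed and well ordered, and the accumulation points of $\V_n$ lie in $\V_{n-1}$. So the $(n_0+1)$-st derived set of $\V\cap(0,v]$ is empty, and the order type of $\V\cap(0,v]$ is less than $\omega^{n_0+1}$. Therefore, the order type of $\V$ is at most $\omega^\omega$.

For the opposite inequality, fix $n$ and a set $\Sigma=\{0,1,\infty,z_1,\dots,z_n\}$ of $n+3$ points of $\P^1$. Put
\[
X'=\P^1\times\P^1,\qquad D'=(\Sigma\times\P^1)\cup(\P^1\times\Sigma),
\]
and fill some of the nodes $(z_j,z_j)$ by single vectors. The resulting boundary $D''$ is connected, meets every curve, and is not negative semidefinite. So it supports an ample divisor, and the filling is affine. It maps birationally to $(\C^1\setminus\{0,1\})^2$, so it is of log general type.

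By Lemmas \ref{lem:monotone} and \ref{lem:strict}, the volume of such a filling with $k<n$ vectors is a limit of strictly smaller volumes of such fillings with $k+1$ vectors. Thus the $n$-th derived set of $\V$ is nonempty for every $n$. Hence $\V$ has order type $\omega^\omega$.

Finally, surfaces of volume $v$ with no affine line are fillings by single vectors. Suppose that these vectors are unbounded. Then we get a sequence as above with $k<n$ and $\vol(S_i)=v$. By Lemma \ref{lem:strict}, the right-hand side of \eqref{eq:limit} is greater than $v$; a contradiction. So these surfaces lie in finitely many families. The diffeomorphism type is constant in each family by Ehresmann's theorem. \qed

\section{Geometric consequences}\label{sec:consequences}

\subsection{Proof of Theorem \ref{thm:linear}\ref{it:pi1}}
Let $(X',D')$ be as in Theorem \ref{thm:linear}\ref{it:structure}, and let $M$ be the boundary of a tubular neighborhood of $D'$. The surface $S'=X'\setminus D'$ is affine and open in $S$, so the maps $\pi_1(M)\to\pi_1(S')\to\pi_1(S)$ are surjective.

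The manifold $M$ is glued from circle bundles over the punctured components of $D'$, along one torus for each node. A component of geometric genus $g_i$ with $m_i$ punctures contributes at most $2g_i+m_i+1$ generators. Each torus contributes at most one more. There are fewer than $p_a(D')+\#D'$ nodes, so $5c(X',D')$ generators suffice.

Over any field, $b_1(S)$ is at most this number, $b_2(S)=\etop(S)-1+b_1(S)$, and the higher Betti numbers vanish. We conclude by \eqref{eq:BMY}. \qed

\subsection{Boundary graphs}

\begin{prop}\label{prop:boundary}
Let $(X,D)$ be a minimal nc pair such that $S=X\setminus D$ is affine, is of log general type and contains no affine line. Put $e=\etop(S)$.
\begin{enumerate}
\item\label{it:core} The number of maximal twigs of $D$, the number of components not contained in twigs, and $p_a(D)$ are at most $Ce$, where $C$ is an absolute constant.
\item\label{it:types} The surfaces $S$ as above with given $e$ and a given weighted graph of $D$ have at most $n(e)$ diffeomorphism types, where $n(e)$ depends only on $e$.
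\end{enumerate}
\end{prop}

\begin{proof}
\ref{it:core} Let $(X',rD')$ be an almost minimal model of $(X,rD)$. By Section \ref{sec:bounds} and \eqref{eq:BMY}, $c(X',D')$ is bounded linearly in $e$. By Lemma \ref{lem:filling}\ref{it:nolines}, $D$ consists of the proper transform of $D'$ and of at most two twigs over each filled node. Also, $p_a(D)\leq p_a(D')$. This proves \ref{it:core}.

\ref{it:types} Over a node filled by $(u,w)$, the two possibly empty twigs resolve the cones spanned by $(u,w)$ and one of the coordinate axes. So their discriminants are $u$ and $w$.

The divisor $D$ is not a rational chain, for otherwise $K_X+D$ would meet an ample divisor supported on $D$ negatively. So each of the above twigs, if nonempty, is obtained from a maximal twig of $D$ by deleting at most $\#D'$ last components. Given the graph of $D$, the number of possible vectors is therefore bounded in terms of $e$.

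The same is true for the number of families and of nodes. The family, the nodes and the vectors determine the diffeomorphism type of $S$.
\end{proof}

A $\Q$-acyclic surface of log general type contains no affine line \cite{MT92}. Moreover, $D$ becomes snc after at most $p_a(D)$ blowups. So the case $e=1$ of part \ref{it:core} contains the Finiteness Conjecture.

\subsection{Proof of Theorem \ref{thm:curves}}
Put $S=\P^2\setminus\bar E$ and let $(X',D')$ be as in Theorem \ref{thm:linear}\ref{it:structure}.

\ref{it:Cremona} The pair $(X',D')$ belongs to one of finitely many families depending only on $e$. Rationality of surfaces is a deformation invariant, so all geometric fibers of this family are rational. After shrinking the base and making a finite base change, the complement of the boundary has an open subset isomorphic, over the base, to the complement of a relative planar curve.

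By Noetherian induction on the base, $X'\setminus D'$ contains the complement of a planar curve of degree bounded in terms of $e$. Since $X'\setminus D'$ is open in $S$, this proves \ref{it:Cremona}.

\ref{it:special} Assume that $S$ contains no affine line and no annulus. Then $S=X'\setminus D'$. Since $\bar E$ is irreducible, $S$ has only constant units, and $\Pic S$ has order $\deg\bar E$. So the components of $D'$ freely generate a sublattice of index $\deg\bar E$ in the unimodular lattice $\Pic X'$. By \eqref{eq:matrix},
\[
(\deg\bar E)^2=|\det[D_i\cdot D_j]|\leq\prod_i\sum_j|D_i\cdot D_j|\leq\exp(4c(X',D')).
\]
We conclude by Theorem \ref{thm:linear}\ref{it:structure} and \eqref{eq:BMY}.

\ref{it:group} This follows from Theorem \ref{thm:linear}\ref{it:pi1} and \eqref{eq:BMY}.

\ref{it:Zariski} Curves of the same combinatorial type have the same $e$. Contracting corresponding $(-1)$-curves in their total transforms, we get minimal nc pairs with the same weighted graph. Now apply Proposition \ref{prop:boundary}\ref{it:types}. \qed

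\end{document}
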